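\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\lin}{lin}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Toric varieties of small degree]{Polarized toric varieties of small degree in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be an $n$-dimensional lattice polytope whose $h^*$-polynomial has degree $d\geq1$ and leading coefficient $k$. We prove that $P$ is a join if $n\geq 2d+k$ and a lattice pyramid if $n\geq 4d+k-2$. The first bound is sharp for all $d$ and $k$, and the second is sharp up to a summand $O(\log d)$. Among spanning polytopes, the largest dimension of a non-pyramid is exactly $3d+k-2$, and it is attained by a unique polytope. This removes the Gorenstein hypothesis from the conjecture of Batyrev and Juny and from the decomposition theorem of Knupfer and Nill. It also replaces the doubly exponential dimension bound which follows from the work of Haase, Nill and Payne by a linear one.
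\end{abstract}

\maketitle

\section*{Introduction}

A {\sl polarized toric variety} is a pair $(X,L)$, where $X$ is an $n$-dimensional normal projective toric variety and $L$ is an ample Cartier divisor. Let $r$ be the least positive integer such that $K_X+rL$ has a section, and put
\[ d:=n+1-r,\qquad k:=h^0(X,K_X+rL). \]
A Gorenstein Fano variety with $-K_X=rL$ has $k=1$, and it is a Del Pezzo variety if $d=2$. Passing to the cone over $(X,L)$ changes neither $d$ nor $k$. A classification in arbitrary dimension therefore depends on knowing how large $n$ can be when $X$ is not a cone.

Let $P\subset M_\R$ be the lattice polytope of $(X,L)$. Then $d$ is the {\sl degree} and $k$ is the {\sl leading coefficient} of the polynomial
\[ h^*_P(t)=(1-t)^{n+1}\sum_{j\geq0}|jP\cap M|\,t^j , \]
and cones correspond to lattice pyramids, which we simply call {\sl pyramids}. A pyramid is a special case of a {\sl free join} (see \ref{split}). The polytope $P$ is {\sl Gorenstein} if $-K_X=rL$, and it is {\sl spanning} if its lattice points affinely generate $M$.

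Polytopes of degree $1$ were classified in \cite{BN07}. Batyrev and Juny \cite{BJ10} found all Gorenstein polytopes of degree $2$. Their list led them to conjecture that a Gorenstein non-pyramid has dimension at most $3d-1$, with a unique extremal example. Nill proved the inequality \cite{Nil24}. Knupfer and Nill \cite{KN26} settled the uniqueness, and they showed that every Gorenstein polytope with $n>2d$ is a free join. These proofs rely on the duality of Gorenstein polytopes.

Much less was known without the Gorenstein condition. Hofscheier and Kurylenko recently proved that $n>2d$ forces lattice width one \cite{HK26}. Haase, Nill and Payne \cite{HNP09} proved Batyrev's conjecture that the normalized volume $V$ of $P$ is bounded in terms of $d$ and $k$. By \cite{Bat06}, only finitely many non-pyramids then exist for given $d$ and $k$, and by \cite{Nil08} their dimension is less than $(V-1)(2d+1)$. But $V$ can be doubly exponential in $d$ already for $k=1$ \cite{ZPW82}, so this route cannot give a realistic bound for the dimension.

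In this paper we show that the true bounds are linear for all lattice polytopes.

\begin{main}\label{A}
Let $P$ be an $n$-dimensional lattice polytope of degree $d$ with leading coefficient $k$. If $n\geq 2d+k$, then $P$ is a join of two proper faces. If in addition $P$ is spanning or Gorenstein, then the join can be chosen to be free. For all $d,k\geq1$ there is a spanning polytope of dimension $2d+k-1$ which is not a join.
\end{main}

\begin{main}\label{B}
Let $P$ be as above, with $d\geq1$, and assume that $P$ is not a pyramid.
\begin{enumerate}
\item One has $n\leq 4d+k-3$. For all $d,k\geq1$ there are examples with $n\geq 4d+k-8-3\log_2d$.
\item If $P$ is spanning or Gorenstein, then $n\leq 3d+k-2$. Equality holds if and only if $P$ is the free join of $d-1$ unit squares and the prism $S_k\times[0,1]$ over the $k$-dimensional basic simplex.
\end{enumerate}
\end{main}

The maximal dimensions are collected in the table below. Its first row is due to \cite{Nil24,KN26} and receives a new proof here. In the last entry we do not determine the exact value.

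\begin{center}
\smallskip
\begin{tabular}{l|c|c}
Polytopes & Not a join & Not a pyramid\\ \hline
Gorenstein & $2d$ & $3d-1$\\ \hline
spanning & $2d+k-1$ & $3d+k-2$\\ \hline
arbitrary & $2d+k-1$ & $4d+k-O(\log d)$
\end{tabular}
\smallskip
\end{center}

The number $3d-1$ turns out to have a meaning for every lattice polytope, whatever the value of $k$:

\begin{main}\label{C}
Every lattice polytope of degree $d\geq1$ has a face of degree $d$ and of dimension at most $3d-1$.
\end{main}

We now describe the ideas of the proofs. Take an interior lattice point $m$ of least degree in the cone over $P$, and write it as a positive combination of linearly independent lattice points of $P$. As in \cite{HNP09}, we separate the integral coefficients from the fractional ones. Then we adjoin the other lattice points of $P$ in small groups, which we call {\sl ears}. This resembles Reay's decomposition of positive bases \cite{Rea65}. If the dimension is large, then many ears allow one to exchange some summands of $m$ for equally many others without leaving the interior of the cone. At most $k-1$ of these exchanges can move $m$. On the other hand, exchanges which fix $m$ can be avoided until $P$ falls apart as a join. Neither duality nor Cayley decompositions are needed.

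For Theorem \ref{B}(1) we also average over a compact abelian group. For simplices this is the familiar group of lattice points in the fundamental parallelepiped. In that case the bound $n\leq4d-2$ is due to Nill \cite{Nil08}, and Higashitani related the extremal examples to binary simplex codes \cite{Hig19}. For general point configurations the group was introduced in \cite{HK26}.

\medskip

Section 1 fixes the notation. Section 2 develops the properties of ears and proves Theorem \ref{C}. In Section 3 we prove a decomposition theorem which refines Theorem \ref{A}. Section 4 contains the proof of Theorem \ref{B}. In Section 5 we apply the results to Minkowski sums and to minimal log discrepancies of toric singularities.

\section{General properties of point configurations}

For a finite subset $G$ of a real vector space, we denote by $\lin G$ its linear span and by $\Z G$ the group it generates. We denote by $G^+$ the set of linear combinations of $G$ in which every coefficient is positive. Thus $G^+$ is the relative interior of the cone over $G$, and $\emptyset^+=\{0\}$.

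\begin{dfn}
A {\sl configuration} in a lattice $\Lambda$ of rank $D\geq1$ is a finite set $A\subset\Lambda$ which spans $\Lambda_\R$ and on which some linear function $\deg:\Lambda_\R\to\R$ equals $1$. Let $C$ be the cone generated by $A$. We define
\[ r:=\min\{\deg x : x\in\Lambda\cap\inter C\},\qquad d:=D-r, \]
and we let $k$ be the number of points of $\Lambda\cap\inter C$ of degree $r$.

We call $A$ {\sl spanning} if $\Z A=\Lambda$. We call it {\sl Gorenstein} if there is a point $m\in\Lambda$ with $u(m)=1$ for all primitive inner facet normals $u$ of $C$. In the latter case $\Lambda\cap\inter C\subset m+C$, so that $\deg m=r$ and $k=1$.
\end{dfn}

\begin{exam}
The configuration of an $n$-dimensional lattice polytope $P\subset M_\R$ is $A=(P\cap M)\times\{1\}$ in $\Lambda=M\oplus\Z$. Here $D=n+1$. By Ehrhart reciprocity, $d$ and $k$ are the degree and the leading coefficient of $h^*_P$. Note that
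\[ r-d=n+1-2d. \]
\end{exam}

\begin{dfn}\label{split}
A {\sl splitting} of $A$ is a partition $A=A_1\sqcup\dots\sqcup A_q$ with $\Lambda_\R=\bigoplus_i\lin A_i$. We regard $A_i$ as a configuration in $\Lambda_i:=\Lambda\cap\lin A_i$. The splitting is {\sl free} if $\Lambda=\bigoplus_i\Lambda_i$. We call $A$ {\sl indecomposable} if it has no splitting into two non-empty parts. We call it a {\sl pyramid} if it has a free splitting one of whose parts is a single point.

If $A$ comes from a polytope $P$, then the parts of a splitting come from faces of $P$. We then say that $P$ is the {\sl join}, respectively the {\sl free join}, of these faces.
\end{dfn}

Every splitting of a spanning configuration is free. Any lattice polytopes have a free join, and its $h^*$-polynomial is the product of their $h^*$-polynomials \cite{HT09}. A polytope of degree $0$ has normalized volume $1$, so it is a basic simplex. For the equality case of Theorem \ref{B}(2) we use the following result.

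\begin{theo}[\cite{BN07}]\label{deg1}
An $n$-dimensional lattice polytope of degree $1$ is either an $(n-2)$-fold pyramid over the triangle $2S_2$, or the Cayley polytope of $n$ segments $[0,\theta_i]\subset\R$ with $\theta_i\in\Z_{\geq0}$. In the second case its normalized volume is $\theta_1+\dots+\theta_n$.
\end{theo}

For every configuration $A$ we make the following choices once and for all. We fix a point $m\in\Lambda\cap\inter C$ of degree $r$. By Carath\'eodory's theorem, there is a linearly independent set $F\subset A$ with
\[ m=\sum_{v\in F}\lambda_vv,\qquad \lambda_v>0. \]
A non-zero linear function which is non-negative on $C$ is positive at $m$, hence at some point of $F$. Therefore
\begin{equation}\label{interior}
F^++C\subset\inter C .
\end{equation}
In particular $\lambda_v\leq1$, since otherwise $m-v$ would be an interior lattice point of degree $r-1$. We put
\[ E:=\{v\in F:\lambda_v=1\},\quad W:=F\setminus E,\quad \sigma:=\sum_{v\in W}(1-\lambda_v),\quad c:=D-|F|. \]

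\begin{lem}\label{frame}
One has $r=|E|+|W|-\sigma$, $\;d=c+\sigma$ and $|W|\leq2\sigma$.
\end{lem}

\begin{proof}
The two equalities follow from $r=\sum_v\lambda_v$. The point
\[ \sum_{v\in E}v+\sum_{v\in W}(1-\lambda_v)v=2\sum_{v\in E}v+\sum_{v\in W}v-m \]
lies in $\Lambda\cap F^+$. By \eqref{interior}, its degree $|E|+\sigma$ is at least $r$.
\end{proof}

\section{Ears and interior lattice points}

\begin{dfn}
A {\sl stage} is a set $G$ with $W\subset G\subset A$ such that the lattice point
\[ m_G:=m-\sum_{v\in E\setminus G}v \]
lies in $G^+$. For example, $W$ and $A$ are stages.
\end{dfn}

\begin{lem}\label{normals}
Let $G$ be a stage and $v\in E\setminus G$. Then there is a linear function $u_v$ which is non-negative on $C$, vanishes on $(G\cup E)\setminus\{v\}$ and has $u_v(v)=1$. In particular, $E\setminus G$ is linearly independent modulo $\lin G$.
\end{lem}

\begin{proof}
The lattice point $m-v$ lies in $((G\cup E)\setminus\{v\})^+$. It has degree $r-1$, so it lies on the boundary of $C$. Choose a linear function $u\neq0$ which is non-negative on $C$ and vanishes at $m-v$. Then $u$ vanishes on $(G\cup E)\setminus\{v\}$, and $u(v)=u(m)>0$. It remains to rescale $u$.
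\end{proof}

\begin{dfn}
An {\sl ear} of a stage $G$ is a non-empty set $Z\subset A\setminus(G\cup E)$ which is minimal with the property $Z^+\cap\lin(G\cup E)\neq\emptyset$. Its {\sl rank} is $\rho:=|Z|-1$.
\end{dfn}

\begin{rem}\label{circuits}
Consider the linear relations among the images of the points of $A\setminus(G\cup E)$ in $\Lambda_\R/\lin(G\cup E)$. The relations with non-negative coefficients form a pointed polyhedral cone, and the ears are the supports of its extremal rays. So an ear supports only one relation up to a scalar, and its image spans a space of dimension $\rho$.

Since $m\in A^+\cap\lin(G\cup E)$, there is a relation with all coefficients positive. Hence every point of $A\setminus(G\cup E)$ belongs to an ear, and the relations supported on ears span the space of all relations.
\end{rem}

Let $Z$ be an ear of $G$. We write its relation as
\begin{equation}\label{ear}
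\sum_{z\in Z}\mu_zz=\sum_{v\in E\setminus G}\nu_vv+g,\qquad \mu_z>0,\quad g\in\lin G .
\end{equation}
Applying $u_v$, we see that $\nu_v\geq0$. We put
\[ I:=\{v\in E\setminus G:\nu_v>0\},\qquad G':=G\cup Z\cup I. \]

\begin{prop}\label{exchange}
For every $x\in G^+$, both points $x+\sum_{z\in Z}z$ and $x+\sum_{v\in I}v$ lie in $(G')^+$. The set $G'$ is a stage, and $|I|\leq|Z|$.
\end{prop}

\begin{proof}
For small $\varepsilon>0$ we have $x\pm\varepsilon g\in G^+$, and \eqref{ear} gives
\begin{align*}
x+\sum_{z\in Z}z&=(x+\varepsilon g)+\sum_{z\in Z}(1-\varepsilon\mu_z)z+\sum_{v\in I}\varepsilon\nu_vv,\\
x+\sum_{v\in I}v&=(x-\varepsilon g)+\sum_{z\in Z}\varepsilon\mu_zz+\sum_{v\in I}(1-\varepsilon\nu_v)v.
\end{align*}
This proves the first statement. Now take $x=m_G$. The second line shows that $G'$ is a stage. The first line and \eqref{interior} show that
\[ m_G+\sum_{z\in Z}z+\sum_{v\in E\setminus G'}v \]
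is an interior lattice point of $C$. Its degree is $r+|Z|-|I|$, whence $|I|\leq|Z|$.
\end{proof}

\begin{dfn}
The ear $Z$ is {\sl tight} if $|I|=|Z|$. It is {\sl neutral} if its {\sl displacement}
\[ \delta:=\sum_{z\in Z}z-\sum_{v\in I}v \]
vanishes. Comparing degrees, we see that neutral ears are tight.

A {\sl chain} is a sequence of stages $W=G_0\subset G_1\subset\dots\subset G_l$ in which $G_j=G_{j-1}\cup Z_j\cup I_j$ arises as above from an ear $Z_j$ of $G_{j-1}$. We write $\rho_j$ and $\delta_j$ for the rank and the displacement of $Z_j$.
\end{dfn}

Let $G$ be the last stage of a chain. By \ref{circuits}, we have $\dim\lin(G\cup E)=|F|+\sum_j\rho_j$. So $\sum_j\rho_j\leq c$, with equality if and only if $G\cup E$ spans $\Lambda_\R$. Using \ref{normals} and \ref{frame}, we obtain
\begin{equation}\label{dim}
\dim\lin G=|W|+\sum_j(\rho_j+|I_j|),\qquad \deg m_G=|W|-\sigma+\sum_j|I_j|.
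\end{equation}
The number $|I_j|-\rho_j$ equals $1$ for a tight ear and is at most $0$ for any other ear. Since $|W|\leq2\sigma$, it follows that
\begin{equation}\label{count}
2\deg m_G-\dim\lin G\;\leq\;\sum_j(|I_j|-\rho_j)\;\leq\;\#\{j: Z_j\text{ is tight}\}.
\end{equation}
For $G=A$ the left hand side is $r-d$. The next two propositions control the two kinds of tight ears.

\begin{prop}\label{moves}
Let $G$ be the last stage of a chain in which exactly $t$ ears are tight but not neutral. Then $G^+$ contains at least $t+1$ lattice points of degree $\deg m_G$. In particular, $t\leq k-1$.
\end{prop}

\begin{proof}
Let $T$ be the set of indices of these ears, and let $S\subset T$. We start from $m_W$. At the $j$-th step we add the sum of $Z_j$ if $j\in S$, and the sum of $I_j$ otherwise. By \ref{exchange}, the resulting lattice point $m_G+\sum_{j\in S}\delta_j$ lies in $G^+$. Its degree is $\deg m_G$.

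Choose a linear function $f$ with $f(\delta_j)\neq0$ for all $j\in T$. Begin with $S=\{j\in T:f(\delta_j)<0\}$, and reverse the membership in $S$ of the elements of $T$ one after another. The value of $f$ increases each time, so we get $t+1$ different points. Adding $\sum_{v\in E\setminus G}v$ turns them into interior lattice points of $C$ of degree $r$.
\end{proof}

\begin{prop}\label{neutral}
If a stage $G$ has no non-neutral ear, then
\[ \lin G\cap\lin(A\setminus G)=0. \]
\end{prop}

\begin{proof}
Let $x$ lie in the intersection. Write $x=y+y'$, where $y'\in\lin(E\setminus G)$ and $y=\sum\alpha_aa$ is a combination of the points $a\in A\setminus(G\cup E)$. Then $(\alpha_a)$ is a relation modulo $\lin(G\cup E)$, so by \ref{circuits} it is a linear combination of relations supported on ears. For a neutral ear this relation has equal coefficients, and $\sum_{z\in Z}z=\sum_{v\in I}v\in\lin(E\setminus G)$. Hence $y$ and $x$ lie in $\lin(E\setminus G)$. By \ref{normals}, $x=0$.
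\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
As long as $G\cup E$ does not span $\Lambda_\R$, the stage $G$ has an ear of positive rank (see \ref{circuits}). So there is a chain with all $\rho_j\geq1$ whose last stage $G$ satisfies $\lin(G\cup E)=\Lambda_\R$. Then $\lin G$ is the common kernel of the functions $u_v$, $v\in E\setminus G$. Thus $C':=C\cap\lin G$ is a face of $C$, and it is non-zero because $c+\sigma=d>0$. Since $|I_j|\leq\rho_j+1\leq2\rho_j$, formula \eqref{dim} gives
\[ \dim C'\leq2\sigma+3c\leq3d. \]
The point $m_G$ lies in the relative interior of $C'$. If $x$ is any lattice point in this relative interior, then $x+\sum_{v\in E\setminus G}v\in\inter C$, so $\deg x\geq\deg m_G$. Hence the face of $P$ corresponding to $C'$ has degree $\dim C'-\deg m_G=D-r=d$.
\end{proof}

\section{Decomposition into joins}

\begin{prop}\label{indec}
If $A$ is indecomposable, then $r-d\leq k$. If equality holds and $D>1$, then $W=\emptyset$, every ear of the empty stage is neutral, and there is a chain ending with $A$ in which only the first ear is neutral.
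\end{prop}

\begin{proof}
For $D=1$ we have $r-d=2r-1\leq1$. Let $D>1$. By \ref{neutral}, every stage other than $\emptyset$ and $A$ has a non-neutral ear. So a chain with a non-empty last stage can be continued by non-neutral ears until it reaches $A$.

Suppose that $W\neq\emptyset$, or that $W=\emptyset$ has a non-neutral ear. Then there is a chain ending with $A$ and having no neutral ears, so \eqref{count} and \ref{moves} give $r-d\leq k-1$.

In the remaining case, note that $A\neq E$, because $A$ is indecomposable. So the empty stage has an ear, and this ear is neutral. We begin the chain with it, continue by non-neutral ears, and obtain $r-d\leq k$.
\end{proof}

\begin{dfn}
A configuration is {\sl critical} if it is indecomposable and $r-d=k=1$. For a polytope the numerical conditions mean that $n=2d$ and that $h^*_P$ is monic.
\end{dfn}

A point and a unit square are critical. Critical polytopes take the place of the centrally thin Gorenstein polytopes of \cite{KN26}. The following covering property will serve as a substitute for duality.

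\begin{lem}\label{cover}
Let $A$ be critical. For every $b\in\Lambda_\R$, the coset $b+\Z A$ contains a point of $\inter C$ of degree at most $r$. In particular, $A$ is spanning.
\end{lem}

\begin{proof}
The last statement follows from the first one and from $k=1$. The case $D=1$ is clear. Let $D>1$, and take the chain $\emptyset=G_0\subset\dots\subset G_l=A$ from \ref{indec}. By \ref{moves}, no ear after the first one is tight. Since $r-d=1$, inequality \eqref{count} forces
\[ |Z_1|=|I_1|,\qquad |Z_j|=|I_j|+1\quad(j\geq2). \]

{\sc Step 1}: {\sl One has $\delta_j\in\lin G_{j-1}$.} For $j=1$ we have $\delta_1=0$. Let $j\geq2$, $G=G_{j-1}$ and $Z=Z_j$. Some point of $Z^+$ lies in $\lin(G\cup E)$. Using a large multiple of $m_G\in G^+\cap\lin E$, we get a non-negative combination of $Z\cup(G\setminus E)$ which lies in $\lin E$ and has positive coefficients on $Z$. By \ref{circuits}, the empty stage therefore has an ear $Z'\subset Z\cup G$ which meets $Z$. This ear is neutral, so $\sum_{z\in Z'}z=\sum_{v\in I'}v$ for some $I'\subset E$. Hence
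\[ \sum_{z\in Z'\cap Z}z-\sum_{v\in I'\setminus G}v\in\lin G. \]
The minimality of $Z$ gives $Z'\cap Z=Z$, and then $I'\setminus G=I_j$.

{\sc Step 2}: {\sl For $b\in\lin G_j$, the coset $b+\Z G_j$ contains a point of $G_j^+$ of degree at most $|I_1|+\dots+|I_j|$.} We use induction on $j$, the case $j=0$ being trivial. Write
\[ b\equiv\sum_{z\in Z_j}\alpha_zz+\sum_{v\in I_j}\beta_vv \pmod{\lin G_{j-1}}. \]
Let $\{\cdot\}\in[0,1)$ denote the fractional part. For $s\in\R$ put
\[ y_s:=\sum_{z\in Z_j}\{s+\alpha_z\}z+\sum_{v\in I_j}\bigl(1-\{s-\beta_v\}\bigr)v,\qquad \varphi(s):=\deg y_s-|I_j|. \]
The function $\varphi$ is periodic and continuous from the right, and its mean value is $(|Z_j|-|I_j|)/2$. We claim that $\varphi(s)\leq0$ for some $s$. For $j=1$ this holds because the mean value is $0$. For $j\geq2$ let $\gamma=\sum\alpha_z+\sum\beta_v$. Then $\varphi(s)-\{s+\gamma\}$ takes integral values and has mean value $0$. If it is negative at some $s$, then $\varphi(s)<0$. Otherwise it vanishes identically, and $\varphi(-\gamma)=0$.

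Fix such an $s$. By Step 1, we have $b-y_s\in b'+\Z G_j$ for some $b'\in\lin G_{j-1}$. Let $x'\in(b'+\Z G_{j-1})\cap G_{j-1}^+$ be given by the induction hypothesis. Then $x'+y_s$ lies in $b+\Z G_j$ and satisfies the degree bound. It lies in $G_j^+$, as one sees by writing it as $(x'-\varepsilon\delta_j)+(y_s+\varepsilon\delta_j)$ with small $\varepsilon>0$.

For $j=l$ the bound in Step 2 is $|E|=r$.
\end{proof}

We can now prove the decomposition theorem. To the empty set we assign the invariants $r=d=0$ and $k=1$.

\begin{theo}\label{dec}
Every configuration has a splitting $A=A_0\sqcup A_1\sqcup\dots\sqcup A_q$, in which $A_0$ may be empty and $A_1,\dots,A_q$ are non-empty and indecomposable, with the following properties. We write $r_i,d_i,k_i$ for the invariants of $A_i$.
\begin{enumerate}
\item The component $m_i\in\lin A_i$ of $m$ is a lattice point of degree $r_i$. One has $r=\sum r_i$, $\;d=\sum d_i$ and $k\geq\prod k_i$.
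\item One has $r_0-d_0\leq k_0-1$ and $r_i-d_i\leq k_i$ for $i\geq1$. Consequently,
\begin{equation}\label{parts}
r-d\leq q+\sum_{i=0}^q(k_i-1)\leq q+k-1.
\end{equation}
\item At least $r-d-k$ of the parts $A_1,\dots,A_q$ are critical. If $k=1$, then at least $r-d$ of them are critical.
\item If $A$ is spanning or Gorenstein and $A_i$ is critical, then the splitting $A=A_i\sqcup(A\setminus A_i)$ is free.
\end{enumerate}
\end{theo}

\begin{proof}
Starting from $W$, we build a chain of non-neutral ears for as long as possible. Let $A_0$ be its last stage. By \ref{neutral}, $A=A_0\sqcup(A\setminus A_0)$ is a splitting. We split $A\setminus A_0$ further into indecomposable parts $A_1,\dots,A_q$.

(1) The components of $m$ are the lattice points $m_0=m_{A_0}$ and $m_i=\sum_{v\in E\cap A_i}v$ for $i\geq1$. We have $\inter C=A_0^+\times\dots\times A_q^+$. So $m_i\in A_i^+$, and $m_i$ has the least degree in $\Lambda_i\cap A_i^+$, since otherwise we could lower the degree of $m$. The three formulas follow.

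(2) The inequality for $A_0$ follows from \eqref{count} and \ref{moves}. For $i\geq1$ we apply \ref{indec} to $A_i$. Finally, $\sum(k_i-1)\leq\prod k_i-1$.

(3) Let $p$ be the number of critical parts. For $i\geq1$ the numbers $r_i=|E\cap A_i|$ and $d_i$ are integers. So a non-critical part with $k_i=1$ has $r_i-d_i\leq0$, and by (2) the same holds for $A_0$ if $k_0=1$. Therefore $r-d\leq p+\sum_{k_i\geq2}k_i$. The last sum is at most $\prod k_i\leq k$, and it is empty if $k=1$.

(4) Only the Gorenstein case needs a proof. Let $y\in\Lambda$, and let $b$ be its component in $\lin A_i$. We have to show that $b\in\Lambda$. By \ref{cover}, there is a point $x\in(b+\Z A_i)\cap A_i^+$ with $\deg x\leq r_i$. The cone $C_i$ over $A_i$ is cut out in $\lin A_i$ by those primitive facet normals $u$ of $C$ which vanish on $A\setminus A_i$. For such a normal, $u(b)=u(y)$ is an integer. So $u(x)$ is a positive integer, whereas $u(m_i)=u(m)=1$. It follows that $x-m_i\in C_i$. Since $\deg(x-m_i)\leq0$, we get $x=m_i$, and hence $b\in\Lambda$.
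\end{proof}

The {\sl Cayley polytope} of lattice polytopes $P_1,\dots,P_r\subset\R^d$ is the convex hull of the polytopes $P_j\times\{e_j\}$ in $\R^d\oplus\R^r$. Assume that the Minkowski sum $P_1+\dots+P_r$ is $d$-dimensional and has $k\geq1$ interior lattice points. The last $r$ coordinates of an interior lattice point of the cone are positive. The interior lattice points for which they all equal $1$ correspond to the interior lattice points of the sum. So the Cayley polytope has the invariants $r$, $d$ and $k$, and its dimension is $d+r-1$.

\begin{exam}\label{sharp}
Take $k$ copies of the segment $[0,e_1]\subset\R^d$ together with the $d$ segments
\[ [0,e_2],\ \dots,\ [0,e_d],\ [0,-e_1-\dots-e_d]. \]
The interior lattice points of their sum are $0,e_1,\dots,(k-1)e_1$. So their Cayley polytope has degree $d$, leading coefficient $k$ and dimension $2d+k-1$, and it is spanning. The endpoints of any one copy of $[0,e_1]$ and of the other $d$ segments form a minimal affinely dependent set. Such a set lies in a single factor of any join, so this polytope is not a join.
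\end{exam}

\begin{proof}[Proof of Theorem \ref{A}]
The assumption means that $r-d\geq k+1$. By \ref{indec}, $P$ is a join, and the join is free if $P$ is spanning. If $P$ is Gorenstein, then $k=1$. By \ref{dec} there are at least two critical parts, and each of them splits off freely. The last statement is \ref{sharp}.
\end{proof}

\begin{exam}
A critical polytope need not be Gorenstein. Consider the Cayley polytope of $[0,e_1]$, $[0,e_2]$, $[0,e_3]$ and $\conv(e_1,e_2,e_3)$. It is indecomposable, because any two of the segments and an edge of the triangle give a minimal affinely dependent set. The only interior lattice point of the sum is $(1,1,1)$, so $n=6$, $d=3$ and $k=1$. But this point has lattice distance $2$ from the facet $x_1+x_2+x_3=1$ of the sum.
\end{exam}

\section{The maximal dimension of non-pyramids}

\begin{proof}[Proof of Theorem \ref{B}(2)]
We apply \ref{dec} and denote by $P_i$ the face corresponding to $A_i$. Suppose that $d_i=0$ for some $i\geq1$. Then $P_i$ is an indecomposable basic simplex, that is, a point. By \ref{dec}(4), $P$ would be a pyramid. So $d_i\geq1$ for all $i\geq1$, and $q\leq d-d_0$. Now \eqref{parts} gives
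\[ n+1-2d\leq d+k-1. \]

Assume that equality holds. Then $q=d$ and $d_0=0$. A basic simplex does not satisfy $r_0-d_0\leq k_0-1$, so $A_0$ is empty. For $i\geq1$ we get $d_i=1$ and $r_i=k_i+1$. Since $\sum(k_i-1)=k-1$ and $\prod k_i\leq k$, one of the $k_i$ equals $k$ and the others equal $1$.

The polytope $P_i$ is indecomposable of degree $1$, and both its dimension and its normalized volume equal $k_i+1$. In \ref{deg1} this excludes $2S_2$ and the pyramids over it, and it excludes $\theta_j=0$. So all $\theta_j$ equal $1$, and $P_i\cong S_{k_i}\times[0,1]$. The join is free if $P$ is spanning. If $P$ is Gorenstein, then all $P_i$ are critical, and the join is free by \ref{dec}(4).

Conversely, the free join of $S_k\times[0,1]$ and $d-1$ unit squares is a spanning non-pyramid of dimension $3d+k-2$. Its $h^*$-polynomial is $(1+kt)(1+t)^{d-1}$.
\end{proof}

In general, a point which splits off from $A$ may have lattice distance greater than $1$ from the span of the others. We bound the number of such points by averaging.

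\begin{theo}\label{four}
If a configuration with $d>0$ is not a pyramid, then
\[ D<4d+k-1. \]
\end{theo}

\begin{proof}
By \ref{circuits}, there is a chain whose last stage $G$ satisfies $G\cup E=A$. Put $J:=E\setminus G$. For $v\in J$ the function $u_v$ from \ref{normals} vanishes on $A\setminus\{v\}$. Since $A$ is not a pyramid, $u_v$ takes a non-integral value on $\Lambda$.

Let $Z_j':=Z_j$ if $Z_j$ is tight. Otherwise let $Z_j'$ be obtained from $Z_j$ by deleting one point. We set $B:=F\cup\bigcup_jZ_j'$. By \eqref{ear} and induction on $j$, we have $\lin(G_j\cap B)=\lin G_j$. In particular, $B$ spans $\Lambda_\R$. Consider the compact abelian group
\[ \Gamma:=\Bigl\{\gamma\in(\R/\Z)^B:\sum_{a\in B}\gamma_aa\in\Lambda\Bigr\}. \]
For $\gamma\in\Gamma$, let $x_a(\gamma)$ be the representative of $\gamma_a$ in $(0,1]$ if $a\in F$, and in $[0,1)$ if $a\notin F$. By \eqref{interior}, $\sum_ax_a(\gamma)a$ is an interior lattice point of $C$. Thus
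\begin{equation}\label{pointwise}
\sum_{a\in B}x_a(\gamma)\geq r\qquad\text{for all }\gamma\in\Gamma.
\end{equation}

We average \eqref{pointwise} with respect to the Haar measure. The image $\Gamma_a$ of $\gamma\mapsto\gamma_a$ is either the whole circle or cyclic of some order $h\geq1$. In the first case the mean value of $x_a$ is $\frac12$. In the second case it is $\frac12+\frac1{2h}$ for $a\in F$, and $\frac12-\frac1{2h}$ for $a\notin F$. This gives the following bounds for the mean value of $x_a$.
\begin{itemize}
\item For $a\in W\cup J$ it is at most $\frac34$, because $\Gamma_a\neq0$. For $a\in W$ this is shown by the coefficients of $m$. For $a\in J$ it is shown by any expression in terms of $B$ of a lattice vector on which $u_a$ is not integral.
\item For $a\in I_j$ with $Z_j$ tight it is $\frac12$. Indeed, \eqref{ear} yields a linear relation among the points of $B$ which involves $a$, and the real multiples of this relation lie in $\Gamma$.
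\item For $a\in I_j$ with $Z_j$ not tight it is at most $1$.
\item For $a\notin F$ it is at most $\frac12$.
\end{itemize}
Let $c'$ be the sum of the ranks of the non-tight ears. Adding up, we obtain
\begin{equation}\label{mean}
r\leq\frac34(|W|+|J|)+\sum_j|I_j|+\frac{c'}2 .
\end{equation}
By \ref{frame}, $r=|W|+|J|+\sum_j|I_j|-\sigma$. So \eqref{mean} says that $|W|+|J|\leq4\sigma+2c'$. Let $t$ be the number of tight ears of rank $0$. Using \eqref{dim} and $\sum_j\rho_j=c$, we get
\begin{align*}
D&=|W|+|J|+\sum_j(\rho_j+|I_j|)\\
&\leq4\sigma+4c'+\sum_{Z_j\text{ tight}}(2\rho_j+1)\;\leq\;4\sigma+4c+t=4d+t.
\end{align*}
A tight ear of rank $0$ is a single point outside $E$, so it is not neutral. Hence $t\leq k-1$ by \ref{moves}.

It remains to exclude $D=4d+t$. In this case all tight ears have rank $0$, so $c'=c$, and equality holds in \eqref{mean}. Then \eqref{pointwise} is an equality almost everywhere, and each of the bounds listed above is attained. So $\Gamma_a$ is the circle where the bound is $\frac12$, and it is finite where the bound is $\frac34$ or $1$. Now we average over the identity component of $\Gamma$, which has positive measure. The mean values $\frac12$ and $1$ do not change, while $x_a=1$ on this component for $a\in W\cup J$. Therefore
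\[ r=|W|+|J|+\sum_j|I_j|+\frac c2=r+\sigma+\frac c2 . \]
This contradicts $c+\sigma=d>0$.
\end{proof}

\begin{exam}\label{code}
We modify the simplex codes used in \cite{Hig19} so that the word of maximal weight becomes unique. Let $d\geq3$ and $\ell:=\lfloor\log_2d\rfloor$. Write $d-\ell-2=\sum_{a\in S}2^a$ with $S\subset\{0,\dots,\ell\}$. We form a list $\chi_1,\dots,\chi_D$ of linear functions on $(\Z/2)^{\ell+2}$. It contains each coordinate function twice. For each $a\in S$, it also contains all non-zero linear functions in the first $a+2$ coordinates. Then
\[ D=2(\ell+2)+\sum_{a\in S}(2^{a+2}-1)\geq4d-3\ell-5. \]
For $g\in(\Z/2)^{\ell+2}$ let $w(g)=(\chi_i(g))_i\in\{0,1\}^D$. The block belonging to $a$ contributes $0$ or $2^{a+1}$ to the weight $|w(g)|$. So all weights are even and at most $2d$, and $2d$ is attained exactly for $g=(1,\dots,1)$.

Let $\Lambda$ be generated by $\Z^D$ and the vectors $\frac12w(g)$. The simplex $\conv(e_1,\dots,e_D)$ has the $h^*$-polynomial $\sum_gt^{|w(g)|/2}$ with respect to $\Lambda$. It is not a pyramid, because no $\chi_i$ is zero. So we have found a non-pyramid of degree $d$ with $k=1$ and dimension at least $4d-3\ell-6$.
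\end{exam}

\begin{proof}[Proof of Theorem \ref{B}(1)]
The upper bound is \ref{four} with $D=n+1$. For $d\geq4$, we take the simplex of degree $d-1$ from \ref{code} and form its free join with $S_k\times[0,1]$. This is a non-pyramid of degree $d$ with leading coefficient $k$, and its dimension is at least $4d+k-8-3\log_2d$. For $d\leq3$ the polytope from Theorem \ref{B}(2) already satisfies this inequality.
\end{proof}

\section{Minkowski sums and toric singularities}

The classification in \cite{BJ10} is closely tied to Minkowski decompositions of reflexive polygons. Bounds of the following kind for nef-partitions of reflexive polytopes go back to \cite{BN08}.

\begin{coro}
Let $P_1,\dots,P_r\subset\R^d$ be lattice polytopes of positive dimension whose sum is $d$-dimensional and has $k\geq1$ interior lattice points. Then $r\leq2d+k-1$. If $r>d+k$, then the summands can be divided into two non-empty groups which are parallel to complementary subspaces of $\R^d$. Both bounds are sharp.
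\end{coro}

\begin{proof}
We apply \ref{dec} to the Cayley polytope. The $j$-th Cayley coordinate of $m$ equals $1$, and it is the sum of the corresponding coordinates of the lattice points $m_i\in A_i^+$. So all lattice points of $P_j\times\{e_j\}$ lie in the same part. In particular, no part is a single point. Hence $d_i\geq1$ for $i\geq1$, so $q\leq d$, and \eqref{parts} gives the first statement. If $r-d>k$, then \ref{dec}(2) shows that there are at least two non-empty parts, and this gives the second statement.

The first bound is attained by the box $[0,k+1]\times[0,2]^{d-1}$, written as a sum of unit segments. The second one is sharp by \ref{sharp}.
\end{proof}

We did not assume that $\deg$ is integral on $\Lambda$, so our results also apply to the cones of a fan. Let $U$ be a $D$-dimensional $\mathbb Q$-Gorenstein affine toric variety with a torus fixed point $x$. The primitive generators of its cone form a configuration. The toric prime divisors with centre $x$ correspond to the primitive interior lattice points, and $\deg$ is their log discrepancy. So $r$ is the minimal log discrepancy $\operatorname{mld}_xU$ (see \cite{Bor97}), and $k$ is the number of toric prime divisors computing it.

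\begin{coro}
\leavevmode
\begin{enumerate}
\item If $\operatorname{mld}_xU>(D+k)/2$, then $U$ is the quotient of a product of two affine toric varieties of positive dimension by a finite subgroup of the torus.
\item If $\operatorname{mld}_xU\geq(3D+k-1)/4$, then $U\cong U'\times\mathbb A^1$ for an affine toric variety $U'$.
\end{enumerate}
\end{coro}

\begin{proof}
The first statement is \ref{indec}. For $d>0$ the second one is \ref{four}. If $d=0$, then $c=\sigma=0$, so $E$ is a basis of $\Lambda_\R$. By \ref{normals}, it generates $C$. A lattice point outside $\Z E$ would be congruent modulo $\Z E$ to an interior lattice point of degree less than $D=r$. So $\Lambda=\Z E$ and $U\cong\mathbb A^D$.
\end{proof}

\begin{thebibliography}{ZPW82}

\bibitem[Bat06]{Bat06} V. Batyrev, {\em Lattice polytopes with a given $h^*$-polynomial}, Contemp. Math. {\bf 423} (2006), 1--10.

\bibitem[BJ10]{BJ10} V. Batyrev, D. Juny, {\em Classification of Gorenstein toric Del Pezzo varieties in arbitrary dimension}, Mosc. Math. J. {\bf 10} (2010), 285--316; arXiv:0904.1880.

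\bibitem[BN07]{BN07} V. Batyrev, B. Nill, {\em Multiples of lattice polytopes without interior lattice points}, Mosc. Math. J. {\bf 7} (2007), 195--207.

\bibitem[BN08]{BN08} V. Batyrev, B. Nill, {\em Combinatorial aspects of mirror symmetry}, Contemp. Math. {\bf 452} (2008), 35--66.

\bibitem[Bor97]{Bor97} A. Borisov, {\em Minimal discrepancies of toric singularities}, Manuscripta Math. {\bf 92} (1997), 33--45.

\bibitem[HNP09]{HNP09} C. Haase, B. Nill, S. Payne, {\em Cayley decompositions of lattice polytopes and upper bounds for $h^*$-polynomials}, J. Reine Angew. Math. {\bf 637} (2009), 207--216.

\bibitem[HT09]{HT09} M. Henk, M. Tagami, {\em Lower bounds on the coefficients of Ehrhart polynomials}, European J. Combin. {\bf 30} (2009), 70--83.

\bibitem[Hig19]{Hig19} A. Higashitani, {\em Lattice simplices of maximal dimension with a given degree}, Michigan Math. J. {\bf 68} (2019); arXiv:1605.00273.

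\bibitem[HK26]{HK26} J. Hofscheier, V. Kurylenko, {\em A proof of the Cayley lattice polytope conjecture}, arXiv:2612.28834.

\bibitem[KN26]{KN26} J. Knupfer, B. Nill, {\em Decomposing Gorenstein polytopes of large index}, arXiv:2609.18873.

\bibitem[Nil08]{Nil08} B. Nill, {\em Lattice polytopes having $h^*$-polynomials with given degree and linear coefficient}, European J. Combin. {\bf 29} (2008), 1596--1602.

\bibitem[Nil24]{Nil24} B. Nill, {\em Proof of a conjecture of Batyrev and Juny on Gorenstein polytopes}, Discrete Comput. Geom. {\bf 72} (2024); arXiv:2203.04620.

\bibitem[Rea65]{Rea65} J. R. Reay, {\em Generalizations of a theorem of Carath\'eodory}, Mem. Amer. Math. Soc. {\bf 54} (1965).

\bibitem[ZPW82]{ZPW82} J. Zaks, M. A. Perles, J. M. Wills, {\em On lattice polytopes having interior lattice points}, Elem. Math. {\bf 37} (1982), 44--46.

\end{thebibliography}

\end{document}
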